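\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cpbar}{\overline{\CC P}{}^2}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{Exotic pseudofree circle actions on the 5-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A circle action is pseudofree if it has no fixed points and only finitely many non-free orbits. We show that there are infinitely many smooth pseudofree actions on $S^5$, each having a single exceptional orbit of order 19, that are topologically equivalent but pairwise smoothly inequivalent. The same is true for infinitely many other orders.

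The actions come from infinite exotic families of simply connected 4-manifolds with $b_2=1$ and lens space boundary, and we obtain such definite families for every odd value of $b_2$. The main tool is a refinement of the double node construction of Fintushel and Stern. It produces an embedded sphere in the result of knot surgery on an elliptic surface, using three vanishing cycles that need not be parallel.
\end{abstract}

\maketitle

\section{Introduction}

In the early 1970s, Montgomery and Yang \cite{MY} studied smooth circle actions on spheres that are free away from finitely many orbits with finite isotropy. Such actions are called {\it pseudofree}. Their classification in dimension seven depends on general position in the orbit space, and breaks down for $S^5$, where the orbit space is a 4-dimensional orbifold. Indeed, deleting the singular points identifies pseudofree actions on $S^5$ with compact, simply connected smooth 4-manifolds having $b_2=1$ and boundary a union of lens spaces of coprime orders; see Fintushel and Stern \cite{FSpseudo} and Koll\'ar \cite[section 2]{kollar}.

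Much of the work on these actions concerns the possible exceptional orbits. We consider instead the question of uniqueness: does the topological type of a pseudofree action on $S^5$ determine its smooth type, at least up to finite ambiguity? For free actions this is the problem of counting the smooth structures on $\CC P^2$, about which we prove nothing. Our main result is that the answer is negative as soon as one exceptional orbit is allowed.

\begin{theorem}\label{mainthm}
Let $p=27j^2-9j+1$ for an integer $j\geq 1$, so that $p=19,91,217,\ldots$. There are infinitely many smooth circle actions on the standard $S^5$ such that
\begin{itemize}
\item each is free outside a single orbit, whose isotropy group is $\ZZ/p$,
\item any two are conjugate by a homeomorphism of $S^5$, and
\item no two are conjugate by a diffeomorphism, even after an automorphism of the circle.
\end{itemize}
\end{theorem}

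The 4-dimensional statement behind this is the case $r=1$ of the following. We orient $L(p,q)$ as the boundary of the negative definite linear plumbing associated to $p/q$.

\begin{theorem}\label{fillthm}
For integers $r,j\geq 1$, set
\begin{equation}\label{pq}
N=10r-1,\qquad q=Nj^2,\qquad p=(r+2)Nj^2-Nj+1.
\end{equation}
Then $-L(p,q)$ bounds infinitely many smooth, compact, simply connected, positive definite 4-manifolds with $b_2=2r-1$ that are homeomorphic relative to the boundary but pairwise non-diffeomorphic.
\end{theorem}

The first case is $L(19,9)$. Coning off the boundary there gives infinitely many smooth orbifold structures on a log del Pezzo surface of Picard rank one (Corollary \ref{dpcor}).

If one of the requirements in Theorem \ref{fillthm} is dropped, exotic examples are well known. Lens spaces bound infinite simply connected exotic families with indefinite intersection form, by work of Yasui \cite{yasui} and of Etnyre, Min and Mukherjee \cite{EMM}. Closed definite exotic manifolds with fundamental group $\ZZ/2$ were found by Levine, Lidman and Piccirillo \cite{LLP} and by Stipsicz and Szab\'o \cite{SS}. With more complicated boundary, there are the contractible examples of Akbulut and Ruberman \cite{AR}, and Akbulut's infinitely many exotic copies of a knot trace with framing $-2$ \cite{akbulut}. The last paper puts forward the goal of finding small exotic manifolds with simple boundary. We have not found in the literature any simply connected definite example whose boundary is a lens space of order greater than one.

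Our construction uses the knot surgery of Fintushel and Stern \cite{FSknot}. Let $X\to S^2$ be a genus one Lefschetz fibration, and let $X^\circ$ be the complement of an open fibered neighborhood of a regular fiber $T$. For a knot $K\subset S^3$ with exterior $E_K$, one forms
\[
X_K=X^\circ\cup(S^1\times E_K).
\]
The operation replaces a disk in a section of $X$ by a Seifert surface for $K$, so the section is no longer a sphere. In \cite{FSnode}, Fintushel and Stern showed that when $K$ is a twist knot, two parallel vanishing cycles can be used to compress the resulting torus to an immersed sphere with one double point. The next theorem builds directly on their idea. It uses a third vanishing cycle to eliminate the double point and, what matters most here, it does not require the cycles to be parallel.

\begin{theorem}\label{spherethm}
Suppose $X\to S^2$ has a section of square $-r$. Let $\theta_*,\theta_0,\theta_1\subset X^\circ$ be vanishing disks that miss the section and lie over disjoint paths to three distinct critical values. Assume that some class $w\in H_1(T;\ZZ)$ has intersection number $\pm1$ with each of the three vanishing cycles. Then for every integer $n$ there are a knot $K$ with Alexander polynomial
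\begin{equation}\label{alex}
\Delta_K(t)=nt-(2n-1)+nt^{-1}
\end{equation}
and a fiber-preserving gluing for which $X_K$ contains a smoothly embedded sphere $S$ of square $-r-2$. The intersection $S\cap X^\circ$ consists of the section, the disks $\theta_0$ and $\theta_1$, and a subset of a small neighborhood of $\theta_*$.
\end{theorem}

\subsection*{Outline of proof of Theorem \ref{mainthm}}
Take $p=19$. The rational elliptic surface has a fibration whose singular fibers are three nodal curves and a cycle of nine spheres of square $-2$. The three nodal fibers satisfy the hypothesis of Theorem \ref{spherethm}, although no two of their vanishing cycles are parallel. The sphere $S$ and eight members of the cycle then form a linear plumbing in $X_K$ with weights $-3,-2,\ldots,-2$. Since $b^-(X_K)=9$, the complement $Z$ of the plumbing has $b_2=1$. Two things remain to be checked:
\begin{enumerate}
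\item[i)] that $Z$ is simply connected, and
\item[ii)] that the diffeomorphism type of $Z$ varies with $n$, while its homeomorphism type does not.
\end{enumerate}
The first follows by examining a regular fiber close to the cycle. For the second, $Z$ determines $X_K$, whose Seiberg--Witten invariants determine $n$; the homeomorphisms are supplied by a theorem of Boyer. A circle bundle over $Z$, completed by one exceptional orbit, gives the desired action.

\begin{remark}
None of our actions is linear, since a linear pseudofree action with one exceptional orbit leads to $\pm L(p,1)$. We do not know whether a linear pseudofree action has exotic copies, and we do not treat actions with more than one exceptional orbit.
\end{remark}

\subsection*{Organization}
Section \ref{backsec} collects the facts we need about lens spaces, elliptic fibrations and knot surgery. Theorem \ref{spherethm} is proved in section \ref{spheresec}. In section \ref{fillsec} we deal with points (i) and (ii) for all $r$ and $j$, which proves Theorem \ref{fillthm}, and in section \ref{actionsec} we pass to circle actions.

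\section{Background and Preliminary Results}\label{backsec}

\subsection{Fillings of lens spaces}
Write $p/q=[a_1,\ldots,a_\ell]=a_1-1/[a_2,\ldots,a_\ell]$ with all $a_i\geq2$, and abbreviate a string of $k$ twos by $2^{[k]}$. Let $P$ be the linear plumbing of spheres with squares $-a_1,\ldots,-a_\ell$. It is a neighborhood of the exceptional set in the minimal resolution of a cyclic quotient of $\CC^2$. Its boundary is $L=L(p,q)$, and $\pi_1(L)$ is generated by a meridian of the first sphere.

By a {\it filling} we mean a smooth, compact, oriented, simply connected 4-manifold $Z$ with an identification $\partial Z=-L$. The lattice $\Lambda=H_2(Z;\ZZ)$ fits in an exact sequence
\[
0\longrightarrow\Lambda\longrightarrow\Lambda^*\stackrel{\partial}{\longrightarrow}H_1(L;\ZZ)\longrightarrow0.
\]
We use the following case of Boyer's classification \cite[Theorem 0.7 and Proposition 0.8]{boyer}. The obstructions in the general statement vanish because the fillings are smooth and $L$ is a rational homology sphere.

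\begin{theorem}[Boyer]\label{boyerthm}
If there is an isometry between the lattices of two fillings that commutes with the maps $\partial$, then the identity of $L$ extends to a homeomorphism between the fillings.
\end{theorem}

\begin{lemma}\label{homeolemma}
The positive definite fillings of $-L(p,q)$ with a given second Betti number fall into finitely many homeomorphism classes relative to the boundary. If $b_2=1$ and $p$ is prime, there is at most one class.
\end{lemma}

\begin{proof}
There are finitely many positive definite lattices of given rank and determinant $p$, and finitely many maps $\partial$ for each. In rank one, $\Lambda=\langle p\rangle$, and $\partial$ is specified by the image of a generator of $\Lambda^*$. The self-linking number of that image is prescribed, so for prime $p$ the image is unique up to sign. As $-1$ is an isometry of $\Lambda$, Theorem \ref{boyerthm} gives both claims.
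\end{proof}

\begin{lemma}\label{diffeolemma}
If two positive definite fillings $Z$ and $Z'$ with $b_2>0$ are diffeomorphic, then $Z\cup_LP$ and $Z'\cup_LP$ are diffeomorphic as oriented manifolds.
\end{lemma}

\begin{proof}
A diffeomorphism $Z\to Z'$ must preserve orientation. By Bonahon \cite{bonahon}, the orientation-preserving mapping class group of $L(p,q)$ is generated by the map induced by complex conjugation of $\CC^2$ and, when $q^2\equiv1$ modulo $p$, the map induced by exchanging the coordinates. Both lift to the minimal resolution, and therefore extend over $P$.
\end{proof}

\subsection{Elliptic fibrations}
Our Lefschetz fibrations have nonseparating vanishing cycles, and a fiber may contain several critical points. We refer to \cite[Chapter 8]{GS} for the general theory.

\begin{lemma}\label{fiblemma}
For each $r\geq1$ there is a genus one Lefschetz fibration $X\to S^2$ with a section of square $-r$, whose singular fibers are $2r+1$ nodal curves and one cycle of $N=10r-1$ spheres of square $-2$. For a suitable system of disjoint vanishing paths, the vanishing cycle of each nodal fiber meets the vanishing cycle $w$ of the remaining fiber once.
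\end{lemma}

\begin{proof}
The mapping class group of a torus with one boundary component is generated by right-handed twists $a$ and $b$ along curves meeting once, subject to $aba=bab$. Let $w$ be the curve for $b$. The kernel of the action on homology is generated by the boundary twist $\delta=(ab)^6$, which is central. Put $a_k=b^kab^{-k}$; this is the twist along a curve meeting $w$ once.

The element $ab^3$ acts on homology with trace $-1$, so its cube is a power of $\delta$. Comparing exponent sums gives the familiar relation $\delta=(ab^3)^3=a_0a_3a_6b^9$. By conjugating this and the braid relation, we find
\[
\delta=a_ka_{k+3}a_{k+6}\,b^9\qquad\mbox{and}\qquad a_ka_{k+1}=b\,a_k
\]
for all $k$. Hence
\[
a_k\delta=a_ka_{k+1}a_{k+4}a_{k+7}\,b^9=a_{k+1}a_{k+5}a_{k+8}\,b^{10},
\]
and by induction $\delta^r$ is a product of $2r+1$ twists $a_k$ followed by $b^{10r-1}$. This factorization defines a Lefschetz fibration with a section of square $-r$. We represent the last $N$ twists by disjoint parallel curves, and place the corresponding critical points in a single fiber.
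\end{proof}

\subsection{Knot surgery}
Write $\TT=\RR/\ZZ$. For a knot $K$, identify $\partial E_K$ with $K\times\TT$ so that $K\times\{0\}$ is a Seifert longitude $\lambda$. Then
\[
S^1\times\partial E_K=K\times\TT^2
\]
is a torus bundle over $K$. The first homology of its fiber is generated by the meridian $\mu$ and the class $\sigma$ of the $S^1$ factor. A gluing $\phi:S^1\times\partial E_K\to\partial X^\circ$ is {\it fiber-preserving} if it carries these tori to fibers of $X$. We always orient $S^1\times E_K$ so that the orientation of $X^\circ$ extends over $X_K$.

For a closed, oriented, simply connected 4-manifold $Y$ with $b^+\geq1$, let $M(Y)$ be the largest absolute value of a Seiberg--Witten invariant of $Y$, taken over all spin$^c$ structures, and over both chambers if $b^+=1$. This is an invariant of oriented diffeomorphism type, and it is finite. For $b^+=1$, finiteness holds because for a fixed metric only finitely many small-perturbation invariants are nonzero, and the invariants in the two chambers differ by at most 1.

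\begin{prop}\label{swprop}
Suppose $X$ has $12r>0$ critical points, the gluing is fiber-preserving, and $K$ satisfies \eqref{alex} with $n\geq1$. Then $X_K$ is simply connected, with $b^+=2r-1$ and $b^-=10r-1$, and
\[
M(X_K\#k\cpbar)\geq n\qquad\mbox{for all }k\geq0.
\]
If $r=1$, the oriented diffeomorphism type of $X_K$ determines $n$.
\end{prop}

\begin{proof}
Use $\phi$ to attach $D^2\times\TT^2$ to $X^\circ$, with $\partial D^2=K$. The result is a genus one Lefschetz fibration with $12r$ critical points. By Moishezon's theorem \cite{moishezon} it is the elliptic surface $E(r)$, and $\{0\}\times\TT^2$ is a regular fiber. Thus $X_K$ is obtained by knot surgery, in the sense of \cite{FSknot}, on a regular fiber of $E(r)$. Such a fiber lies in a cusp neighborhood and has simply connected complement, so $X_K$ is simply connected and has the intersection form of $E(r)$.

For $r\geq2$, the theorem of \cite{FSknot} gives the Seiberg--Witten polynomial of $X_K$ as $\pm(t-t^{-1})^{r-2}\Delta_K(t^2)$, whose extreme coefficients are $\pm n$. For $r=1$ we have $b^-=9$, so the small-perturbation invariant does not depend on the metric. It is determined by $\Delta_K$, has absolute value $n$ on $\pm[T]$, and vanishes on all other classes (\cite{szabo,FSknot}; see \cite[section 2.3 and Lemma 5.1]{FSnode}). The inequality for $k>0$ follows from the blowup formula \cite{FSblowup}.
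\end{proof}

\section{Embedded Spheres after Knot Surgery}\label{spheresec}

We now turn to Theorem \ref{spherethm}. Our knots bound a Hopf band with one further band attached. After the vanishing disk $\theta_*$ is added, each boundary circle of the Hopf band can be joined to a meridian by an annulus. Replacing the Hopf band by these two annuli changes the Seifert surface into a pair of pants. The annuli will be sufficiently far apart that we can wind them independently around the $S^1$ factor, and this lets them end on different vanishing cycles.

\subsection{The knots}
Decompose the 3-sphere as
\[
S^3=N_0\cup(\TT^2\times[0,1])\cup N_1,
\]
with coordinates $(x,y,t)$ on the middle piece. The solid torus $N_0$ is attached at $t=0$ so that the circles $y=\mathrm{const}$ are meridians, and $N_1$ is attached at $t=1$ so that the circles $x=\mathrm{const}$ are meridians. Thus $y$ is a coordinate on the core $L_0$ of $N_0$, and $x$ is a coordinate on the core $L_1$ of $N_1$. The annulus
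\[
H=\{x=y+t/4\}
\]
extends radially into the solid tori to give a Hopf band $\widehat H$ with boundary $L_0\cup L_1$. We set $x_0=0$ and $x_1=\frac14$, so that the boundary circle of $H$ at $t=i$ is $\{x=x_i+y\}$.

Fix $\epsilon=\frac1{100}$ and let $D=[\frac12,\frac12+\epsilon]\times[2\epsilon,3\epsilon]\subset\TT^2$. Note that $D\times[0,1]$ misses $H$. Let $B_0$ be the part of $N_0$ with $y\in[2\epsilon,3\epsilon]$, and let $B_1$ be the part of $N_1$ with $x\in[\frac12,\frac12+\epsilon]$. Then
\[
B=B_0\cup(D\times[0,1])\cup B_1
\]
is a ball. Inside $B$, attach to $\widehat H$ a band joining $L_0$ to $L_1$, in such a way that the resulting embedded surface $\widehat F$ is orientable. It has genus one, and its boundary is a knot $K$.

\begin{lemma}\label{knotlemma}
For every integer $n$, the band can be chosen so that \eqref{alex} holds.
\end{lemma}

\begin{proof}
Let $V$ be the Seifert matrix of $\widehat F$ in the basis given by the core of $\widehat H$ and a curve passing once over the band. Its first diagonal entry is $\pm1$. Inserting a full twist in the band changes the second diagonal entry by $1$ or $-1$, as we choose, and leaves the other entries fixed. So we can arrange $\det V=n$. For a genus one surface, $\Delta_K(t)=1+(\det V)(t-2+t^{-1})$.
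\end{proof}

Choose a tubular neighborhood of $K$ that agrees with $N_0\cup N_1$ outside $B$ and meets $\widehat F$ in a collar of $K$. Then $E_K$ contains $R\times[0,1]$, where $R=\TT^2\setminus\inte D$. The Seifert surface $F=\widehat F\cap E_K$ is the union of $H$ and a band in $B$, attached along the arcs $H\cap B_0$ and $H\cap B_1$. We take $\lambda=\partial F$.

We mark three points of $K$ outside $B$: the point $z_*\in L_0$ with $y=\frac12$, and the points $z_i\in L_1$ with $x=x_i$, for $i=0,1$.

\subsection{A pair of pants}
Let $s\in\TT$ be the coordinate on the circle factor of $S^1\times E_K$, and regard $F$ as lying at $s=0$. The circle
\[
m_*=\{y=\tfrac12,\ t=0,\ s=\tfrac12\}
\]
is a meridian of $K$, lying in the boundary fiber over $z_*$. Give $S^1\times E_K$ either orientation. Let $W$ be the result of attaching a 2-handle $h$ along a thin neighborhood of $m_*$, with framing $-1$ relative to the boundary fiber.

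\begin{prop}\label{pantsprop}
For any integers $k_0$ and $k_1$ there is a smooth, properly embedded pair of pants $\Sigma\subset W$, whose boundary $\lambda'\cup m_0\cup m_1$ lies in $S^1\times\partial E_K$ away from the attaching region of $h$, such that:
\begin{enumerate}
\item[(a)] forgetting $s$ maps $\lambda'$ diffeomorphically onto $\lambda$;
\item[(b)] the curve $m_i$ lies in the boundary fiber over $z_i$, and represents $\mu+k_i\sigma$ up to orientation;
\item[(c)] $\Sigma$ has a nowhere vanishing normal vector field that points in the meridional direction along $\lambda'$, and along each $m_i$ is tangent to $\partial W$ and transverse to the boundary fiber.
\end{enumerate}
\end{prop}

\begin{proof}
{\it Step 1: An auxiliary fibration.} Let $\Omega=[0,1]\times\TT$ be the annulus with coordinates $(t,s)$, and consider
\[
Y=(R\times\Omega)\cup h\subset W.
\]
The circle $m_*$ lies in a fiber of $R\times\Omega\to\Omega$, where it is the core of the annulus $C=\{|y-\frac12|\leq\epsilon\}\subset R$. Its framings by $\partial_y$ and $\partial_s$ agree, so $h$ has framing $-1$ relative to this fiber as well. Attaching such a handle adds a Lefschetz critical point \cite[section 8.2]{GS}.

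We apply this fact to $C\times\Omega'$, where $\Omega'$ is a small half-disk about $(0,\frac12)$. It gives a Lefschetz fibration $\pi:Y\to\Omega$, with a single critical value $c\in\Omega'$, that equals the product projection outside $(C\times\Omega')\cup h$. Its monodromy is a Dehn twist in $C$. We represent the twist by
\[
\tau(x,y)=(x+\chi(y),y),
\]
where $\chi:[-\frac12,\frac12]\to\RR$ is smooth, vanishes for $|y|\leq\frac12-\epsilon$, and equals $y$ near $\pm\frac12$.

Let $\ell\subset\Omega'$ be a segment from $c$ to the boundary circle $t=0$. Over $\Omega\setminus\ell$, we can trivialize $\pi$ so as to extend the given product structures on $R\times(\Omega\setminus\Omega')$ and $(R\setminus C)\times\Omega$, and so that crossing $\ell$ in one of the two directions acts on the fiber by $\tau^{-1}$. Call that direction {\it forward}.

{\it Step 2: Two annuli.} Choose disjoint, properly embedded arcs $\alpha_0,\alpha_1\subset\Omega\setminus\{c\}$ as follows. The arc $\alpha_i$ starts at $(i,0)$, follows $\{s=0\}$ briefly, crosses $\ell$ exactly once in the forward direction, and ends at a point $(1,s_i)$ with $s_i\neq0$. To see that such arcs exist, suppose first that forward means increasing $s$, and cut $\Omega$ along $s=0$ to obtain a square. Let $\alpha_1$ leave the corner $(1,0)$, pass between $c$ and the side $t=0$, and return to the side $t=1$. Let $\alpha_0$ leave the corner $(0,0)$ and run parallel to $\alpha_1$ on the side away from $c$. In the other case, reflect this picture in $s$.

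For $0\leq\xi\leq1$, consider the simple closed curve
\[
\gamma_{i,\xi}=\{x=x_i+(1-\xi)y+\xi\chi(y),\ -\tfrac12\leq y\leq\tfrac12\}\subset\TT^2.
\]
Here $\gamma_{i,0}$ is the boundary circle of $H$ at $t=i$, and $\tau^{-1}(\gamma_{i,1})$ is the circle $\{x=x_i\}$. Define an annulus $A_i$ by placing one curve in each fiber over $\alpha_i$. Before the crossing of $\ell$ we use the curves $\gamma_{i,\xi}$, letting $\xi$ increase from 0 and reach 1 before the crossing. Afterward we use $\{x=x_i\}$. By a small translation in $x$ over the beginning of $\alpha_i$, we arrange that $A_i$ coincides with $H$ near its initial boundary circle. Every curve used for $A_i$ is a graph over the $y$-circle, and satisfies
\begin{equation}\label{narrow}
|x-x_i|<\tfrac1{10}\qquad\mbox{whenever }|y|\leq3\epsilon.
\end{equation}
In particular these curves miss $D$, so that $A_i\subset Y$.

The two annuli are disjoint because $\alpha_0$ and $\alpha_1$ are. They meet $S^1\times B$ only in the arcs $H\cap B_0$ and $H\cap B_1$. Therefore
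\[
\Sigma_0=(F\setminus H)\cup A_0\cup A_1
\]
is a smooth, properly embedded surface in $W$. It consists of two annuli joined by a band, so it is a pair of pants. Its boundary is $\lambda$ together with the two meridians $\{x=x_i,\ t=1,\ s=s_i\}$.

{\it Step 3: Winding.} The regions
\[
U_i=\{|x-x_i|<\tfrac1{10},\ |y|\leq\epsilon\}\times\Omega\qquad(i=0,1)
\]
are disjoint from each other, from $C\times\Omega$, and from $S^1\times B$. They carry the original coordinates $(x,y,t,s)$, and their faces $t=0,1$ lie in $\partial W$. By \eqref{narrow}, $\Sigma_0\cap U_i=A_i\cap U_i$.

Choose a smooth function $\rho:[-\epsilon,\epsilon]\to[0,1]$ equal to 0 near $-\epsilon$ and to 1 near $\epsilon$. The map
\[
\Phi_i(x,y,t,s)=(x,y,t,s+k_i\rho(y))
\]
is a diffeomorphism of $U_i$. Since $k_i$ is an integer, $\Phi_i$ is the identity near $y=\pm\epsilon$. The compact set $A_i\cap U_i$ stays away from the sides $|x-x_i|=\frac1{10}$, so replacing it by its image under $\Phi_i$, for $i=0,1$, produces another smooth, properly embedded pair of pants $\Sigma$.

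Only the $s$-coordinate has been changed, which gives (a). The meridian over $z_i$ passes once through the strip $|y|\leq\epsilon$, and acquires $k_i$ turns in the $s$-direction there. Orienting $\mu$ by increasing $y$ on $\partial N_1$, we obtain (b).

{\it Step 4: The normal field.} The field $\partial_x$ is transverse to $H$. Since $F$ is two-sided, it extends to a field transverse to $F$ in $E_K$ and tangent to $\partial E_K$ along $\lambda$. The twist $\tau$ preserves $\partial_x$, so $\partial_x$ is also a well-defined field tangent to the regular fibers of $\pi$. It is nowhere tangent to $A_i$, because the curves defining $A_i$ are graphs over the $y$-circle. This gives a normal field on $\Sigma_0$, and hence on $\Sigma$, as $\Phi_i$ preserves $\partial_x$.

Along $m_i$, the field $\partial_x$ is transverse to the boundary fiber $\{x=x_i,\ t=1\}$. Along $\lambda'$, our field and the meridional field are both tangent to the tori $\{s\}\times\partial E_K$, and both project to fields transverse to $\lambda$. After a change of sign if necessary, the linear homotopy between them is never tangent to $\lambda'$. Performing this homotopy in a collar gives (c).
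\end{proof}

\subsection{Capping off}

\begin{proof}[Proof of Theorem \ref{spherethm}]
Take $K$ from Lemma \ref{knotlemma}. Identify $T$ with a flat torus with origin $o$, and identify its neighborhood in $X$ with $D^2\times T$ so that the section is $D^2\times\{o\}$. The curves $v_*=\partial\theta_*$, $v_0=\partial\theta_0$ and $v_1=\partial\theta_1$ lie in three distinct fibers of $\partial D^2\times T$, and they miss $o$. Orient them to have intersection number $+1$ with $w$. Then $v_*,w$ is a basis for $H_1(T;\ZZ)$, and
\[
v_i=v_*+k_iw\qquad(i=0,1)
\]
for some integers $k_i$.

Any bijection between triples of points on two circles extends to a diffeomorphism, possibly reversing orientation. Choose a diffeomorphism $K\to\partial D^2$ taking $z_*,z_0,z_1$ to the points beneath $v_*,v_0,v_1$. Let
\[
\phi_0:K\times\TT^2\to\partial D^2\times T
\]
be its product with the linear isomorphism taking $\mu$ to $v_*$ and $\sigma$ to $w$. Orient $S^1\times E_K$ compatibly with gluing by $\phi_0$, and apply Proposition \ref{pantsprop} with the integers $k_0,k_1$.

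We make two adjustments to $\phi_0$, neither of which affects orientations. By (a), $\lambda'$ is a section of $K\times\TT^2\to K$. After composing with fiberwise translations, we may therefore assume that $\lambda'$ is carried to $\partial D^2\times\{o\}$. The images of $m_*,m_0,m_1$ are now simple closed curves in fibers $T\setminus\{o\}$, homologous up to sign to $v_*,v_0,v_1$. Nonseparating simple closed curves in a once-punctured torus are determined up to isotopy by their homology classes. So a further fiberwise isotopy, supported near these three fibers and away from the section, gives a fiber-preserving gluing $\phi$ with
\[
\phi(\lambda')=\partial D^2\times\{o\},\qquad\phi(m_*)=v_*,\qquad\phi(m_i)=v_i.
\]
It carries the meridional field along $\lambda'$ to a constant field tangent to $T$.

Form $X_K$ using $\phi$. A vanishing disk has self-intersection $-1$ relative to the fiber framing of its boundary. Hence the union of $S^1\times E_K$ with a thin neighborhood of $\theta_*$ is a copy of $W$. Let $\theta$ be the disk in which the section meets $X^\circ$. The disks $\theta,\theta_0,\theta_1$ are disjoint, and they meet $W$ only along $\partial\Sigma$. After smoothing,
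\[
S=\Sigma\cup\theta\cup\theta_0\cup\theta_1
\]
is an embedded sphere.

To compute its square we use the field in (c), which has no zeros on $\Sigma$. On $\partial\theta_i$ it gives the fiber framing, so each $\theta_i$ contributes $-1$. On $\partial\theta$ it gives the framing that extends over the deleted disk $D^2\times\{o\}$ in $X$, so $\theta$ contributes $-r$. Thus $S\cdot S=-r-2$.
\end{proof}

\section{Definite Fillings}\label{fillsec}

Fix $r,j\geq1$, and let $N,p,q$ be as in \eqref{pq}. We take the fibration and vanishing paths of Lemma \ref{fiblemma}. Let $\theta_*,\theta_0,\theta_1$ be the vanishing disks of three nodal fibers, chosen so that the path for $\theta_0$ is adjacent, in the cyclic order on $\partial D^2$, to the path leading to the cycle of spheres. For each $n\geq1$, Theorem \ref{spherethm} provides a manifold $X_K$ and a sphere $S\subset X_K$.

\subsection{A chain of maximal length}
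Label the components of the cycle $\Theta_0,\ldots,\Theta_{N-1}$ in cyclic order, with $\Theta_0$ meeting the section. The sphere $S$ meets the cycle in just one point, transversely on $\Theta_0$.

If $j=1$, put $X_n=X_K$, and let $\Gamma$ be the chain $S,\Theta_0,\ldots,\Theta_{N-2}$.

If $j\geq2$, blow up the point $\Theta_0\cap\Theta_{N-1}$. Then blow up $j-2$ more times, always at the point where the proper transform of $\Theta_0$ meets the newest exceptional sphere. Call the result $X_n$. Let $\Gamma$ consist of $S$ and all the components of the total transform of the cycle, except the last exceptional sphere. This is again a linear chain beginning with $S$.

The negatives of the squares along $\Gamma$ are
\[
(r+2,\ 2^{[N-1]})\qquad\mbox{or}\qquad(r+2,\ j+1,\ 2^{[N-2]},\ 3,\ 2^{[j-2]})
\]
in the two cases. We have $[2^{[N-1]}]=N/(N-1)$, while for $j\geq2$
\[
[3,2^{[j-2]}]=\frac{2j-1}{j-1},\qquad[2^{[N-2]},3,2^{[j-2]}]=\frac{Nj-1}{Nj-j-1}.
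\]
In both cases, therefore, the part of the chain after $S$ has continued fraction $Nj^2/(Nj-1)$, and the whole chain has continued fraction
\[
r+2-\frac{Nj-1}{Nj^2}=\frac pq.
\]

Let $P$ be a regular neighborhood of $\Gamma$, and define
\[
Z_n=X_n\setminus\inte P.
\]
Then $\partial Z_n=-L(p,q)$. The chain is negative definite of length $N+j-1$, which equals $b^-(X_n)$ by Proposition \ref{swprop}. Consequently $Z_n$ is positive definite, with $b_2=2r-1$.

\subsection{The fundamental group}

\begin{prop}\label{pioneprop}
The manifold $Z_n$ is simply connected.
\end{prop}

\begin{proof}
We work in $X_n\setminus\Gamma$, which deformation retracts to $Z_n$, with a base point in $P\setminus\Gamma$. Let $G$ be the image of $\pi_1(P\setminus\Gamma)$ in $\pi_1(X_n\setminus\Gamma)$. It is a finite cyclic group generated by a meridian $g$ of $S$. Since $X_n$ and $P$ are simply connected, $G$ normally generates $\pi_1(X_n\setminus\Gamma)$. It suffices to show that $G$ is trivial.

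Let $T'$ be a regular fiber very close to the cycle, lying over the chosen vanishing path. It meets $\Gamma$ only in one point of $S$. Outside an annulus with core $w$, the fiber $T'$ lies in $P$. For $j=1$, this annulus is the part of $T'$ that runs alongside the omitted sphere $\Theta_{N-1}$. For $j\geq2$, take coordinates at the original node in which the fibration is $\zeta_1\zeta_2$ and $\Theta_0=\{\zeta_1=0\}$. Then $\zeta_1/\zeta_2^{j-1}$ is a coordinate on the omitted sphere, and the annulus is the part of $T'$ where $\kappa^{-1}\leq|\zeta_1/\zeta_2^{j-1}|\leq\kappa$, for large $\kappa$.

Next, carry the curve $\partial\theta_0$ through regular fibers to $T'$, keeping it away from the section. We first move along $\partial D^2$ to the adjacent vanishing path, and then follow that path. The result is a simple closed curve $u\subset T'\setminus S$, which we may take to cross the annulus just described exactly once. By our choice of $\theta_0$, the moving curve misses $\Gamma$ except at the start, when it lies on $S$. So $u$ is freely homotopic in $X_n\setminus\Gamma$ to a loop in $P\setminus\Gamma$. Placing the base point on $u$, we conclude that $u$ is conjugate to an element of $G$, and in particular
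\begin{equation}\label{order}
u^{|G|}=1.
\end{equation}

The complement of the annulus in $T'\setminus S$ is a pair of pants contained in $P\setminus\Gamma$. With suitable orientations and base paths, its boundary loops are $w$, $uwu^{-1}$, and a meridian of $S$. Thus
\[
w\in G,\qquad uwu^{-1}\in G,\qquad uwu^{-1}w^{-1}=g^{\pm1}.
\]
The elements $w$ and $uwu^{-1}$ have the same order, so they generate the same subgroup of the finite cyclic group $G$. That subgroup contains $g$, and is therefore all of $G$. It follows that $u$ normalizes $G$.

Suppose $G$ is nontrivial, and let $d$ be the smallest prime dividing $|G|$. Conjugation by $u$ induces an automorphism of $G/G^d\cong\ZZ/d$. Its order divides $d-1$, and by \eqref{order} it also divides $|G|$. These numbers are coprime, so the automorphism is the identity. But then $uwu^{-1}w^{-1}\in G^d$, contradicting the fact that $g$ generates $G$.
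\end{proof}

\subsection{Homeomorphism and diffeomorphism types}

\begin{proof}[Proof of Theorem \ref{fillthm}]
By Proposition \ref{pioneprop}, the $Z_n$ are positive definite fillings of $-L(p,q)$ with $b_2=2r-1$. Lemma \ref{homeolemma} gives an infinite set of indices $n$ for which they are all homeomorphic relative to the boundary. The numbers $M(X_n)$ are finite and satisfy $M(X_n)\geq n$, by Proposition \ref{swprop}, so we can pass to an infinite subset on which they are distinct. Since $X_n=Z_n\cup P$, Lemma \ref{diffeolemma} shows that the corresponding $Z_n$ are pairwise non-diffeomorphic.
\end{proof}

When $r=j=1$ there is no need to discard any indices. Indeed, $p=19$ is prime, so all the $Z_n$ are homeomorphic, and $X_n$ determines $n$ by the last part of Proposition \ref{swprop}. In this case the common topological type has an algebraic model.

\begin{cor}\label{dpcor}
There is a log del Pezzo surface of Picard rank one, with simply connected smooth locus and a single singular point of type $\frac1{19}(1,9)$, that is homeomorphic to infinitely many pairwise non-diffeomorphic smooth orbifolds with the same singularity.
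\end{cor}

\begin{proof}
Blow up the node of a nodal cubic in $\CC P^2$, and then eight successive infinitely near points along one branch. Write $l$ for the class of a line and $e_1,\ldots,e_9$ for the exceptional classes. The proper transform of the cubic and the first eight exceptional curves represent
\[
3l-2e_1-e_2-\cdots-e_9,\quad e_1-e_2,\quad\ldots,\quad e_8-e_9.
\]
They form a chain with continued fraction $[3,2^{[8]}]=19/9$. Contracting it gives a projective surface of Picard rank one. The class $10l-3\sum e_i$ is orthogonal to the chain and is positive on $l$, and its product with the anticanonical class is 3. Hence the contracted surface is log del Pezzo.

The smooth locus contains the complement of the cubic as a Zariski open subset, so its fundamental group is a quotient of $\ZZ/3$. That group is also normally generated by the image of $\pi_1(L(19,9))$, so it is trivial. By Lemma \ref{homeolemma}, the surface is homeomorphic to each of the orbifolds obtained by coning off $\partial Z_n$. A diffeomorphism between two of these orbifolds can be isotoped to preserve the cones, and would then restrict to a diffeomorphism between the manifolds $Z_n$.
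\end{proof}

\section{Circle Actions}\label{actionsec}

It remains to pass from fillings to actions. The smooth correspondence is standard \cite{FSpseudo,kollar}. We recall the construction, since we also need to apply it to homeomorphisms.

\begin{proof}[Proof of Theorem \ref{mainthm}]
Take $r=1$ in Theorem \ref{fillthm}, so that $p=27j^2-9j+1$, and let $\{Z_n\}$ now denote the family obtained there. Write $L=L(p,q)=S^3/(\ZZ/p)$. We have $H^2(Z_n;\ZZ)\cong\ZZ$, and restriction to $H^2(L;\ZZ)\cong\ZZ/p$ is onto because $H_1(Z_n;\ZZ)=0$. Fix homeomorphisms, relative to the boundary, from one member of the family to all the others, and choose generators $\eta_n\in H^2(Z_n;\ZZ)$ that correspond under them. These classes restrict to one generator $\eta$ of $H^2(L;\ZZ)$.

The class $\eta$ is the Euler class of the flat circle bundle given by a faithful character of $\ZZ/p$. Using this character, form
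\[
V=S^1\times_{\ZZ/p}D^4\cong S^1\times D^4.
\]
The circle acts freely on $V$ away from the core, which is an orbit with isotropy $\ZZ/p$, and $\partial V\to L$ has Euler class $\eta$. Let $Q_n\to Z_n$ be the smooth principal circle bundle with Euler class $\eta_n$. We glue by a bundle isomorphism over the identity of $L$ to obtain a closed 5-manifold $Q_n\cup V$ with a pseudofree circle action.

Since $Z_n$ is simply connected and $\eta_n$ is a generator, the connecting map $\pi_2(Z_n)\to\pi_1(S^1)$ is an isomorphism. Thus $Q_n$ is 2-connected. Attaching $V$ amounts to adding a 4-handle and a 5-handle, so $Q_n\cup V$ is also 2-connected. By Smale's classification \cite{smale} it is diffeomorphic to $S^5$.

For any two indices there is a homeomorphism $Z_n\to Z_m$ that is the identity on $L$ and pulls $\eta_m$ back to $\eta_n$. It lifts to an equivariant homeomorphism $Q_n\to Q_m$. On $\partial V$ the lift is multiplication by a continuous map $L\to S^1$. Since $H^1(L;\ZZ)=0$, that map is null-homotopic and extends over $Z_n$. Dividing by the extension makes the lift the identity on $\partial V$, and it then extends by the identity over $V$. So the actions are topologically conjugate.

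Finally, suppose that a diffeomorphism $Q_n\cup V\to Q_m\cup V$ is equivariant up to an automorphism of the circle. It preserves the exceptional orbit. By uniqueness of invariant tubular neighborhoods \cite[Chapter VI, section 2]{bredon}, we may assume that it preserves $V$. It then descends to a diffeomorphism $Z_n\to Z_m$, and so $n=m$.
\end{proof}

\end{document}
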